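\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\ii}{\mathbf i}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\G}{\Gamma}
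\newcommand{\La}{\Lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}

\title[Typical solutions of the non-linear Beam equation]{Typical solutions of the non-linear Beam equation:\\ almost periodicity on flat two-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the beam equation on a flat two-dimensional torus, with an analytic non-linearity which has a quadratic term. For almost every torus and mass we prove that small, even, random Gevrey initial data lie on full-dimensional invariant tori, with probability tending to one. No potential or Fourier multiplier is added to the equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{The phase space}
Let $g$ be a positive definite quadratic form on $\R^2$, with polar form $g(a,b)$, and let $\Delta_g=\sum g_{ij}\partial_i\partial_j$ on $\T^2=(\R/2\pi\Z)^2$. The Laplacian of any flat two-torus can be written in this way. For $m>0$ consider
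\begin{equation}\label{beam}
u_{tt}+\Delta_g^2u+mu+f(u)=0,\qquad u(t,-x)=u(t,x)\in\R .
\end{equation}
The Fourier coefficients $u_a=u_{-a}$ are real and are indexed by $\cL=\Z^2/\pm$. Put
$$\lambda_a=\sqrt{g(a)^2+m},\qquad z_a=\tfrac12(u_a-\ii\lambda_a^{-1}\dot u_a).$$
We fix $0<\theta\le10^{-6}$ and work in the Gevrey space $\mathcal G$ with norm $\sup_a|z_a|e^{|a|^\theta/2}$.

\subsubsection{The linear equation}
When $f=0$ the equation reads $\dot z_a=\ii\lambda_az_a$. The phase space is then the union of the invariant tori $\{|z_a|=\text{const},\ a\in\cL\}$, and all solutions are almost periodic. On a typical torus every mode is excited.

\subsubsection{A perturbation problem}
Does a typical torus survive when $f\ne0$? In finite dimension this is what the KAM theorem asserts.

For PDE's most of the theory concerns finite-dimensional tori. See \cite{K87,KP} in one space dimension, \cite{Bo98,EK} for the multidimensional Schr\"odinger equation, and \cite{GY,EGK1,EGK2} for the multidimensional beam equation. These tori say nothing about typical initial data.

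Infinite-dimensional tori were first found for equations containing infinitely many free parameters, usually a convolution potential \cite{Bo96,P02,Bo05,BMP,CGP}. For higher space dimension see \cite{NG,CWW}. For the Schr\"odinger equation on the circle with a random convolution potential, most small Gevrey data are known to be almost periodic \cite{BCGP}.

Without such parameters, infinite-dimensional tori were constructed in \cite{BGR} and full-dimensional ones in \cite{BP}, both for Schr\"odinger equations on the circle. See \cite{WY,H} for other one-dimensional equations. In \cite{BGR,BP} the modes are added successively, with very rapidly decreasing amplitudes. As explained in \cite{BP}, this gives neither typical solutions nor tori which are maximal in the sense of \cite{Bo05}. For typical data one has stability over long finite times \cite{BFG}, also on flat tori of higher dimension \cite{BC}.

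\subsubsection{Conditions on the non-linearity and on the data}
We make two assumptions.
\begin{itemize}
\item[R] {\it -- quadratic term.} $f$ is real analytic near $0$, $f(0)=f'(0)=0$ and $f''(0)\ne0$.
\item[D] {\it -- random data.} The initial datum is
$$z^0_a=\eps\,e^{-|a|^\theta}\gamma_a,\qquad a\in\cL.$$
The $\gamma_a$ are independent. They are either all standard complex Gaussians, or all uniformly distributed in the annulus $1\le|\gamma|\le2$.
\end{itemize}
We denote the law of $z^0$ by $\PP_\eps$.

\subsubsection{The theorem}
\begin{theorem*}
Assume R and D. For Lebesgue almost every $(g,m)$ the following holds with a probability which tends to $1$ as $\eps\to0$. There exist $\om\in\R^{\cL}$ and a continuous injection $\Phi:\T^{\cL}\to\mathcal G$ such that
\begin{itemize}
\item[(i)] $\Phi(0)=z^0$, and $t\mapsto\Phi(\varphi+t\om)$ solves \eqref{beam} for every $\varphi\in\T^\cL$;
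\item[(ii)] the $\om_a$ are rationally independent and $|\om_a-\lambda_a|\le3\eps\jb a^{-2}$;
\item[(iii)] for all $a$ and $\varphi$,
$$|\Phi_a(\varphi)-e^{\ii\varphi_a}z_a^0|\le\eps^{3/2}\jb a^{-1/2}e^{-|a|^\theta}.$$
\end{itemize}
In particular the solution starting at $z^0$ is global, almost periodic, and dense in a full-dimensional invariant torus.
\end{theorem*}

To our knowledge the theorem is new in two respects, and would be so also for a non-integrable equation on the circle.
\begin{itemize}
\item It describes most small solutions, for all times, of an equation with only finitely many constants. These are the three coefficients of $g$ and the mass, and they are fixed before $\eps\to0$.
\item For the second law in D, (iii) gives $\frac12|z_a^0|\le|z_a(t)|\le2|z^0_a|$ for all $a$ and $t$. So the tori are maximal in the sense of \cite{Bo05}.
\end{itemize}

Evenness removes the double frequencies $\lambda_a=\lambda_{-a}$. We do not treat general data, the square torus, the case $f''(0)=0$, or dimensions above two. The bound on $\theta$ is not optimized.

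\subsubsection{A non-perturbative twist}
Four constants do not suffice to control all the divisors $k\cdot\om$, so these must be moved by the amplitudes $\xi_b\approx|z_b|^2$. One usually shows that the twist $\partial\om/\partial\xi$ is close to an explicit invertible matrix. Here $\partial\om_a^2/\partial\xi_b$ contains, already at leading order, the fractions
\begin{equation}\label{poles}
\frac{f''(0)^2}{\om_{b\pm a}^2-(\om_b\pm\om_a)^2},
\end{equation}
whose denominators are themselves small divisors.

We therefore never invert the twist, and use its poles instead. As a function of $b$, \eqref{poles} is singular along lines and ellipses which determine $a$. Given $k$, we select a dominant mode $a$. We then find a lattice point $b$, a {\it probe}, close to a curve of $a$ and far from the curves of the other relevant modes. The amplitude $\xi_b$ moves $k\cdot\om$, and $b$ can be taken so low that this amplitude has a wide range. In this way the frequencies of a typical solution are shown to satisfy a Brjuno type condition. This is the main new point, and it occupies Section \ref{sTwist}.

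The tori are given by a Lindstedt series with counterterms, see \cite{M,E} and, in infinite dimension, \cite{CGP}. We bound it by doubling the order as in \cite{Br}, treating the frequencies as variables as in \cite{P82}. The use of the momentum in \eqref{order} comes from \cite{Bo05}. Extending the counterterms to all frequencies, and then solving for the frequencies, is a standard device, cf.\ \cite{BMP,BCGP}.

\subsubsection{Notation and conventions}
$\jb a=\max(1,|a|)$ and, as in \cite{EGK2}, $[a-b]=\min|a\pm b|$. Integer vectors $k\in\Z^\cL$ have finite support, $|k|_1=\sum|k_a|$, $\jb k=\max_{a\in\supp k}\jb a$, and $\ee_a$ is the standard basis.

It suffices to consider $\rho=(g,m)$ in a compact cube $\cD\subset\R^4$ of admissible parameters. We define the integer $L$ by
$$e^{-L-1}<\eps\le e^{-L},$$
and always assume that it is large. The symbol $o(\cdot)$ refers to $L\to\infty$, uniformly in all modes, levels and truncations. Constants, including those in $\lesssim$ and $\asymp$, may depend on $f,\theta,\cD$. In Sections \ref{sTwist} and \ref{sProof} they may also depend on $\rho$, and so may the lower bound on $L$. Throughout,
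$$\de=\tfrac1{100},\qquad \kappa=\theta/3,\qquad K_n=2^nL,\qquad N_n=(2K_n)^{1/\theta}.$$

\section{Preliminaries}

\subsection{An algebra of formal series}
We use the weights
$$\varpi_a=\min(L+|a|^\theta,K_*),\qquad L\le K_*\le\infty .$$
A finite cap $K_*$ will be needed only in the proof of Lemma \ref{lPoly}. From Corollary \ref{cLip} on, $K_*=\infty$ unless otherwise stated. We shall often {\it truncate at $M$}, that is, discard all variables and equations with $|a|>M$.

Let $w_a,\bar w_a$, $a\in\cL$, be independent variables and $\xi_a=w_a\bar w_a$. For a monomial $\mm=w^\alpha\bar w^\beta$ let $k(\mm)=\alpha-\beta$. The indices $a_1,\dots,a_r$ of its factors, listed by decreasing length, are its {\it legs}. Put
$$\wt\mm=\sum\varpi_{a_i},\qquad S(\mm)=\Big\{\sum s_ia_i:\ s_i=0,\pm1\Big\}\subset\Z^2 .$$
A {\it term} is a pair $(\mm;a)$ with $r\ge1$ and $a=\pm a_1\pm\dots\pm a_r$. We call $a$ its {\it output} and $\s=\wt\mm-\varpi_a$ its {\it order}. Linear terms have order $0$. The terms $(w_a\xi^\alpha;a)$ and $(\bar w_a\xi^\alpha;a)$ are {\it resonant}. Their order is $\s_\alpha=\wt\xi^\alpha$.

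By concavity $|a|^\theta\le|a_1|^\theta+\theta\sum_{i\ge2}|a_i|^\theta$. Hence, for $r\ge2$,
\begin{equation}\label{order}
\s\ge\max\Big(L,\ \frac12\sum_{i\ge2}\varpi_{a_i}\Big).
\end{equation}
(If $\varpi_{a_1}=K_*$, use $\varpi_a\le\varpi_{a_1}$.) A term has {\it level} $n\ge1$ if $K_{n-1}\le\s<K_n$.

A non-decreasing sequence $(\G_n)_{1\le n\le\bar n}$, finite or infinite, is {\it admissible} for a given cap and truncation if
\begin{itemize}
\item $\G_n\ge K_n$ and $\sum K_n^{-1}\log\G_n\le10^{-5}$;
\item at most $\G_n^{1/4}$ monomials have weight $\le2K_n$, and each of them has $\sum\jb{a_i}\le\G_n^{1/4}$.
\end{itemize}
Then, by \eqref{order}, at most $\G_n$ terms have output $a$ and order $<K_n$. Each has degree $<\G_n$ and $\sum_i\jb{a_i}\le\jb a+\G_n$. Terms of order $\ge K_{\bar n}$ are ignored.

Let $K_*=\infty$. A monomial of weight $\le K$ has $\sum|a_i|\le K^{1/\theta}$, and the number of such monomials is at most
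\begin{equation}\label{count}
\inf_{0<s<1}e^{sK}\prod_a(1-e^{-s\varpi_a})^{-2}\le\inf_{0<s<1} e^{sK+Cs^{-2/\theta}}\le e^{CK^{2/(2+\theta)}}.
\end{equation}
For $K\ge L$ this is $\exp o(K^{1-\kappa})$. Thus the {\it standard sequence}
\begin{equation}\label{Gamma}
\log\G_n=\begin{cases}K_n^{1-\kappa},&n\le n_1,\\ K_n^{1-\kappa}+n_1L,&n>n_1,\end{cases}
\end{equation}
is admissible, and $\log\G_n=o(K_n)$. Here $n_1=n_1(L)\to\infty$ will be chosen in Lemma \ref{lFirst}. We shall use \eqref{count} without comment to sum exponentials $e^{-\eta\s}$ over the terms with a given output.

A {\it series} is a formal sum $G=\sum G_{a,\mm}\,\mm\,e^{\ii a\cdot x}$ over terms. It is {\it symmetric} if it is even in $x$ and invariant under the exchange $\iota:w\leftrightarrow\bar w$. Put
$$\|G_a\|_s=\sum_\mm|G_{a,\mm}|e^{-s\s},\qquad\|G\|_s=\sup_a\|G_a\|_s .$$
A {\it scalar series} $h=\sum h_\mm\mm$ contains only $\mm=1$ and monomials for which $(\mm;0)$ is a term. The order of $\mm$ in $h$ is $\wt\mm$, and $\|h\|_s=\sum|h_\mm|e^{-s\wt\mm}$. Clearly $\|hG_a\|_s\le\|h\|_s\|G_a\|_s$.

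If two terms have outputs $p,q$ with $|p|\ge|q|$, the order of their product exceeds the sum of their orders by $\varpi_p+\varpi_q-\varpi_{p+q}\ge\varpi_q/2$. Admissibility gives $\sum e^{-\de\varpi_q/4}=o(1)$, the sum being over $\varpi_q\le 2K_{\bar n}$. Therefore
\begin{equation}\label{product}
\|GG'\|_s\le o(1)\|G\|_s\|G'\|_s,\qquad s\ge\de/2 .
\end{equation}
In particular, if $\|U\|_s\le3$, then $\|f(U)\|_s=o(1)$ and $\|f'(U)Y\|_s\le o(1)\|Y\|_s$.

\subsection{The Lindstedt series}
Let $\om=(\om_a)$ be independent variables and $D=\sum\om_a(w_a\partial_{w_a}-\bar w_a\partial_{\bar w_a})$. We look for a symmetric series $U_a=w_a+\bar w_a+U'_a$, with no resonant terms in $U'$, and for counterterms $\La_a=\sum_{\alpha\ne0}\La_{a,\alpha}\xi^\alpha$, such that
\begin{equation}\label{Lind}
(\mu_a-D^2)U_a+f(U)_a=0,\qquad\mu_a=\om_a^2-\La_a .
\end{equation}
For resonant and non-resonant terms respectively this means
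\begin{equation}\label{rec}
\begin{gathered}
\La_{a,\alpha}=f(U)_{a,w_a\xi^\alpha},\\
\big(\om_a^2-(k(\mm)\cdot\om)^2\big)U_{a,\mm}=\sum_{\beta\ne0}\La_{a,\beta}U_{a,\mm/\xi^\beta}-f(U)_{a,\mm}.
\end{gathered}
\end{equation}
By induction on the degree there is a unique solution. Its coefficients are real rational functions of $\om$, and they do not depend on $\rho$. We regard $\La_{a,\alpha}$ as the coefficient of the term $(w_a\xi^\alpha;a)$.

In the same way, for a symmetric series $G$, the {\it homological equation}
\begin{equation}\label{hom}
(\mu_a-D^2)Y_a+(f'(U)Y)_a-\Xi_aU_a=G_a
\end{equation}
has a unique solution with $Y$ symmetric and free of resonant terms, and $\Xi_a=\sum_\alpha\Xi_{a,\alpha}\xi^\alpha$. Here $\Xi_{a,0}=-G_{a,w_a}$.

The {\it ancestors} of a term are the term itself and all terms met when its coefficient is computed from one of these two recursions.

\begin{lemma}\label{lAnc}
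(i) An ancestor $(\mm';a')$ of $(\mm;a)$ has no larger order, and $S(\mm')\subset S(\mm)$. So the coefficient of $(\mm;a)$ involves only the modes in $S(\mm)$, and is not changed by a truncation which retains them.

(ii) The monomial of an ancestor of $(w_a\xi^\alpha;a)$ is $\nn$ or $w_p\nn$, with $\nn$ dividing $\xi^\alpha$.
\end{lemma}

\begin{proof}
One step leads from $(\mm;a)$ either to a factor, or to $(w_a\xi^\beta;a)$ where $(\mm/\xi^\beta;a)$ is a term. In the second case some legs have been replaced by a signed sum of them. This gives (i). For (ii), if $\xi^\beta$ divides $w_p\xi^\alpha$, then $\beta\le\alpha$, as one sees from the powers of $\bar w$.
\end{proof}

\section{Homological equation}

Fix $C_0$ with $2/C_0\le\lambda_a\jb a^{-2}\le C_0/2$ on $\cD$, and an admissible sequence. Let $\Omega_n(\varkappa)$ be the set of complex $\om$ such that $\varkappa/C_0\le|\om_a|\jb a^{-2}\le C_0/\varkappa$ and
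\begin{equation}\label{dio}
|(k(\mm)\pm\ee_a)\cdot\om|\ge\varkappa\,\G_j^{-1}\jb a^{-5/4}
\end{equation}
for all terms $(\mm;a)$ of level $j\le n$ with $k(\mm)\pm\ee_a\ne0$. In a truncated system only the retained modes are concerned. Applied to $(w_0\mm;0)$, \eqref{dio} also bounds the divisors $k(\mm)\cdot\om$ of scalar series.

\begin{proposition}\label{pBound}
If $\om\in\Omega_n(1/2)$, the coefficients of level $n$ satisfy
$$\jb a^{3/4}|U_{a,\mm}|,\ |\La_{a,\alpha}|\le\G_n^{-20}e^{\de\s}.$$
\end{proposition}

Put $\varkappa_j=\frac12-2^{-j-2}$, $s_0=\de/2$ and $s_{j+1}=s_j+31K_j^{-1}\log\G_{j+1}$. Then $s_j\le\de$. We prove by induction:
\begin{itemize}
\item[$(H_n)$] for $j\le n$, for every further truncation and for $\om\in\Omega_j(\varkappa_j)$, the bound of the proposition holds at level $j$ with $s_j$ in place of $\de$.
\end{itemize}
$(H_0)$ is void. By Lemma \ref{lAnc} we may assume that there are finitely many modes.

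\subsection{The linear estimate}

\begin{lemma}\label{lHom}
Assume $(H_n)$, and let $\om\in\Omega_{n+1}(\varkappa_{n+1})$. Let $K=0$ or $K=K_n$, and suppose $G$ has only terms of order $\ge K$. Then the part of order $<K+K_n$ of the solution of \eqref{hom} satisfies
$$\jb a^{3/4}\|Y_a\|_{s_n}+\|\Xi_a\|_{s_n}\le\G_{n+1}^{11}\|G\|_{s_n}.$$
\end{lemma}

\begin{proof}
Write $\G=\G_{n+1}$ and drop the index $s_n$. The identities below hold for formal series with coefficients rational in $\om$. In the estimates we discard orders $\ge K+K_n$. Then only the coefficients of $U,\La$ of level $\le n$ occur, and for these $\|U'\|$ and $\|\La_a\|$ are $o(1)$.

\smallskip
{\it Derivations.} Let $\cR$ be a derivation in the variables $(w,\bar w,\om)$ such that $\cR w_a$, $\cR\bar w_a$ are sums of terms with output $a$, and $\cR\om_a$ is a scalar series. When $\cR$ acts on a term, the orders add. Put
$$\|\cR\|=\sup_a\Big(\jb a^{-1/2}\big(\|\cR w_a\|+\|\cR\bar w_a\|\big)+\|\cR\om_a\|\Big),$$
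and $V_a=\om_a^{-1}DU_a=w_a-\bar w_a+V_a'$. We claim that
\begin{equation}\label{small}
\jb a^{-1/2}\big(\|\cR U'_a\|+\|\cR V'_a\|\big)+\jb a^{-2}\|\cR\La_a\|\le o(1)\|\cR\| .
\end{equation}
Indeed, a coefficient of level $j\le n$ and output $a$ can be computed in the system truncated at $\jb a+\G_j$. For that system $\Omega_j(\varkappa_j)$ contains the polydisc around $\om$ of radius
\begin{equation}\label{radius}
\G_j^{-5}\jb a^{-5/4}.
\end{equation}
By Cauchy's estimate the $\om$-derivatives together cost a factor $\G_j^5\jb a^{5/4}$. The derivatives in $w,\bar w$ cost $\sum\jb{a_i}^{1/2}\le\jb a+\G_j$. Passing from $U'$ to $V'$ costs $C\G_j^2$, and there are at most $\G_j$ terms. So level $j$ contributes $O(\G_j^{-12})\|\cR\|$, which proves \eqref{small}.

\smallskip
{\it Variation of constants.} Define $\cR$ by
$$\cR U=0,\qquad\cR(DU)=G,\qquad\cR\mu=0 .$$
Explicitly,
\begin{gather*}
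\cR\om_a=\frac{\cR\La_a}{2\om_a},\qquad\cR(w_a+\bar w_a)=-\cR U_a',\\
\cR(w_a-\bar w_a)=\frac{G_a}{\om_a}-\cR V'_a-\frac{V_a\,\cR\La_a}{2\om_a^2}.
\end{gather*}
This system has a unique formal solution, and $\|\cR\|\lesssim\|G\|$ by \eqref{small}. By uniqueness $\iota\cR\iota=-\cR$. So $\cR\om_a$ contains no monomial $\xi^\alpha$.

Next we solve $[\cY,D]=\cR$ for a derivation $\cY$ commuting with $\iota$:
$$-D(\cY\om_a)=\cR\om_a,\qquad(\om_a-D)\cY w_a+w_a\cY\om_a=\cR w_a .$$
The first equation determines $\cY\om_a$ up to a series in $\xi$. We choose this series so that it cancels the monomials $w_a\xi^\alpha$ in the second equation, which can then be solved. We may add to $\cY$ any derivation $\sum h_a(\xi)(w_a\partial_{w_a}+\bar w_a\partial_{\bar w_a})$, since it commutes with $D$. By \eqref{small} this can be done so that $\cY U$ has no resonant terms, at the cost of a constant factor in $\|\cY\|$.

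Apply $\cY$ to \eqref{Lind}. We have
$$[\cY,D^2]U=\cR(DU)+D(\cR U)=G,\qquad D(\cY\mu)=-\cR\mu=0 .$$
Hence the solution of \eqref{hom} is $Y=\cY U$, $\Xi=-\cY\mu$.

\smallskip
{\it Outputs $|a|\le\G^2$.} For these we may truncate at $2\G^2$. Then \eqref{dio} gives $\|\cY\|\lesssim\G^{9/2}\|G\|$, and so $\|Y_a\|+\|\Xi_a\|\le\G^9\|G\|$.

\smallskip
{\it All outputs.} Write \eqref{hom} as
$$(\om_a^2-D^2)Y_a-\Xi_a(w_a+\bar w_a)=G_a+\La_aY_a+\Xi_aU'_a-(f'(U)Y)_a .$$
On non-resonant terms $|\om_a^2-(k(\mm)\cdot\om)^2|\gtrsim\G^{-1}\jb a^{3/4}$. With $A=\sup_a(\|Y_a\|+\|\Xi_a\|)$ we get
$$\G^{-1}\jb a^{3/4}\|Y_a\|+\|\Xi_a\|\lesssim\|G\|+o(1)A .$$
Used for $|a|>\G^2$, together with the previous step, this gives $A\lesssim\G^9\|G\|$. Used once more, for all $a$, it gives the lemma.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Proposition \ref{pBound}]
Assume $(H_n)$, and let $U^<,\La^<$ be the parts of order $<K_n$. Modulo orders $\ge2K_n$, the differences $Y=U-U^<$ and $\Xi=\La-\La^<$ solve \eqref{hom}, where $G_a$ is the part of order $\ge K_n$ of $\La_a^<U_a^<-f(U^<)_a$. By \eqref{product}, $\|G\|_{s_n}\le1$. For $\s\ge K_n$ we have $\G_{n+1}^{11}e^{s_n\s}\le\G_{n+1}^{-20}e^{s_{n+1}\s}$. So Lemma \ref{lHom} gives $(H_{n+1})$.
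\end{proof}

From now on $K_*=\infty$ and $\G_n$ is the standard sequence. Let $\cH(a,\alpha)$ be the set of terms $(\nn;c)$ of order $\le\s_\alpha$ with $S(\nn)\subset S(w_a\xi^\alpha)$. All points of $S(w_a\xi^\alpha)$ lie within $\s_\alpha^{1/\theta}$ of $\{0,\pm a\}$.

\begin{corollary}\label{cLip}
(i) On $\Omega_n(3/4)$, a coefficient of $U$ or $\La$ belonging to a term $(\mm;a)$ of level $n$ has Lipschitz constant $\le\jb a^{1/2}e^{2\de\s}$ with respect to $\max_{p\in S(\mm)}|\om_p|$. On $\Omega_n(1)$ the same number bounds the $\ell^1$-norm of its gradient.

(ii) If $\om\in\Omega_{n+1}(1)$ and $\s_\alpha<K_n$, the solution of \eqref{hom} satisfies
$$|\Xi_{a,\alpha}|\le e^{2\de\s_\alpha}\max_{\cH(a,\alpha)}|G_{c,\nn}|.$$
\end{corollary}

\begin{proof}
(i) For $U$, use Cauchy's estimate on the polydisc \eqref{radius} when the two points are close, and Proposition \ref{pBound} when they are not. This gives the constant $C\jb a^{1/2}\G_n^{-15}e^{\de\s}$. For $\La$, insert this in the first formula of \eqref{rec} and use \eqref{product}. Only outputs of length $\le|a|+N_n$ occur there. In a truncated system $\Omega_n(3/4)$ is a neighborhood of $\Omega_n(1)$, which gives the last claim.

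(ii) The case $\alpha=0$ is trivial. Otherwise take $n$ minimal, restrict $G$ to $\cH(a,\alpha)$ by Lemma \ref{lAnc}, and apply Lemma \ref{lHom} with $K=0$. The loss is $\G_{n+1}^{12}\le e^{\de\s_\alpha}$.
\end{proof}

\section{Small divisors}

\subsection{The non-resonance conditions}
In the next two definitions $s_i\in\{0,\pm1\}$, and $\ell$ is an integer vector with $\sum|\ell_p|\varpi_p\le2K_n$.
\begin{itemize}
\item $\cK_n(a)$ is the set of non-zero vectors $\ell+s_1\ee_a+s_2\ee_p$ with $[a-p]\le N_n$. We put $\cK_n=\bigcup_a\cK_n(a)$.
\item $\cK_n'$ is the set of non-zero vectors $\ell+s_1\ee_p+s_2\ee_q+s_3\ee_r$, where $\min|p\pm q\pm r|\le N_n$ if $s_1s_2s_3\ne0$.
\end{itemize}
Let $Q(k)=\sum k_a\,a\otimes a$. We call $k$ {\it transversal} if $|Q(k)|\ge L\sum|k_a|\jb a^{1/2}$. A real vector $\om$ with $|\om_a-\lambda_a|\le e^{-L}\jb a^{-2}$ is {\it good at level $n$} if
\begin{equation}\label{good}
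\begin{aligned}
|k\cdot\om|&\ge\G_n^{-1}\jb a^{-5/4}&&\text{for all $a$ and all }k\in\cK_n(a),\\
|k\cdot\om|&\ge\G_n^{-1}\jb k^{-7}&&\text{for all transversal }k\in\cK'_n .
\end{aligned}
\end{equation}
By \eqref{order}, a vector which is good at all levels $\le n$ belongs to $\Omega_n(1)$.

\begin{lemma}\label{lClass}
Let $N=N_n$.
\begin{itemize}
\item[(i)] If $|a|\ge N^3$ and $k\in\cK_n(a)\setminus\cK_n(0)$, then $k$ is transversal and $|Q(k)|\gtrsim|a|$.
\item[(ii)] A non-transversal $k\in\cK_n$ has $|k|_1\le K_n$, $\jb k\le2N^3$, and $k_p\ne0$ for some $|p|\le N$. There are at most $\exp o(K_n^{1-\kappa})$ such vectors.
\item[(iii)] A non-transversal $k\in\cK'_n$ belongs to $\cK_{n+n_0}$, where $n_0$ is a constant.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|Q(\ell)|\le N^2$. The symmetric product satisfies $|x\odot y|\gtrsim|x||y|$, so
$$|p\otimes p\pm q\otimes q|\gtrsim\max(|p|,|q|)\,[p-q].$$
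This gives (i), and with it the bounds in (ii). If $k\in\cK_n$ vanishes for $|p|\le N$, then $|k|_1\le2$ and $|Q(k)|\gtrsim\jb k\ge N$, so $k$ is transversal.

For (iii) let $C'$ be large. If at most one $s_i$ is non-zero, then $k\in\cK_n$. Suppose that exactly $p,q$ are present. Then either $[p-q]\le C'N$ and $k\in\cK_{n+n_0}$, or $k$ is transversal by the inequality above.

Suppose finally that $|p|\ge|q|\ge|r|$ are present. If $|r|\le C'N$, we include $\ee_r$ in $\ell$ and get $k\in\cK_{n+n_0}$. Otherwise choose representatives with $|p-q-r|\le N$. Up to sign and to an error $O(|q|N)$, $Q(k)$ is one of
$$2q\odot r,\quad 2r\odot(q+r),\quad 2q\odot(q+r),\quad q^{\otimes2}+r^{\otimes2}+(q+r)^{\otimes2}.$$
Each has size $\gtrsim|q||r|$, so $k$ is transversal.
\end{proof}

\subsection{The frequency map}
Consider each coefficient of level $n$ on the real part of $\Omega_n(1)$, as a function of the variables $\om_p$, $p\in S(\mm)$. By McShane's theorem we extend it to all real values of these variables, keeping the bounds of Proposition \ref{pBound} and Corollary \ref{cLip}(i). In this subsection we use the extended coefficients.

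Let $r_a=\varpi_ae^{-\varpi_a}$, $\om=\lambda(\rho)+\zeta$ with $\zeta$ real, and
$$\cX=\{z:|z_a|\le r_a/2\},\qquad\cO=\{X=(w,\zeta):|w_a|\le r_a,\ |\zeta_a|\le e^{-L}\jb a^{-2}\}.$$
Then $\PP_\eps(\cX)\to1$. On $\cO$, with $\bar w$ the conjugate of $w$, \eqref{order} gives
\begin{equation}\label{mono}
|\nn(w)|\le e^{-0.99\wt\nn},\qquad|\mm(w)|\le r_ae^{-0.99\s}
\end{equation}
for every monomial $\nn$ and every term $(\mm;a)$. Put
\begin{multline*}
Z_a=\tfrac12(U_a+\lambda_a^{-1}DU_a)\\
=w_a+\frac{\zeta_a}{2\lambda_a}(w_a-\bar w_a)+\sum_{\deg\mm\ge2}\frac12\Big(1+\frac{k(\mm)\cdot\om}{\lambda_a}\Big)U_{a,\mm}\mm .
\end{multline*}
On $\cO$ we have
\begin{equation}\label{close}
|Z_a-w_a|\le e^{-0.9L}\jb a^{-3/4}r_a,\qquad|\La_a|\le e^{-1.9L}.
\end{equation}
The equations $Z=z$ and $\mu_a=\lambda_a^2$ can be written
\begin{equation}\label{fix}
X=(z,0)+\cF(X),\qquad\cF_a=\Big(w_a-Z_a,\ \frac{\La_a-\zeta_a^2}{2\lambda_a}\Big).
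\end{equation}
We use the two norms $|X|_s=\sup_a\max(e^{s\varpi_a}|w_a|,\jb a^{-1/2}|\zeta_a|)$, $s=0,\frac12$.

\begin{lemma}\label{lFix}
In both norms, a non-linear term of order $\s$ and output $a$ contributes at most $\jb a^{-3/4}e^{-\s/5}$ to the Lipschitz constant of $\cF_a$ on $\cO$. The Lipschitz constant of $\cF$ is $o(1)$. For $(\rho,z)\in\cD\times\cX$, \eqref{fix} has a unique solution in $\cO$, and two such solutions satisfy
\begin{equation}\label{lip}
|X-X'-(z-z',0)|_0\le o(1)\big(|\rho-\rho'|+\|z-z'\|_{\ell^\infty}\big).
\end{equation}
\end{lemma}

\begin{proof}
Differentiate a monomial of $Z_a$ with respect to a leg $p$, and let $\nn$ be the product of the other legs. Then $\varpi_a\le\varpi_p+\wt\nn$ and $\s\le2\wt\nn$. The contribution is at most
$$\jb a^{-3/4}e^{(\de+o(1))\s}e^{-0.49\wt\nn}.$$
For $\La_a$ the remaining legs also carry at least half of the weight, and we gain the factor $\lambda_a^{-1}$.

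A change of $(X,\rho)$ changes $\om_p$ by at most $\jb p^{1/2}|X-X'|_0+C\jb p^2|\rho-\rho'|$. For $p\in S(\mm)$ we have $\jb p\le\jb ae^{o(\s)}$. Now use Corollary \ref{cLip}(i) and \eqref{mono}. In $Z_a$ all powers of $\jb a$ are absorbed by $r_ae^{\varpi_a/2}$. In $\jb a^{-1/2}\La_a/\lambda_a$ the contribution is at most
$$e^{-0.9\s}\big(\jb a^{-3/2}|X-X'|_0+|\rho-\rho'|\big).$$
The two explicit quadratic expressions in $\cF$ have Lipschitz constant $o(1)$. By \eqref{close} the right-hand side of \eqref{fix} maps $\cO$ into itself, and the contraction principle applies.
\end{proof}

This defines $w(\rho,z)$ and $\om(\rho,z)$ on all of $\cD\times\cX$. Events below are understood to be subsets of $\cX$.

\subsection{Divisors controlled by $g$ and $m$}

\begin{lemma}\label{lTrans}
For almost every $\rho$, the probability that \eqref{good} fails for some level and some transversal $k$ tends to $0$ with $\eps$.
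\end{lemma}

\begin{proof}
Let $k$ be transversal and $0<t<1$. By \eqref{lip}, $k\cdot\om-\sum k_ag(a)$ has Lipschitz constant $O(|Q(k)|/L)$ in $(\rho,z)$. So for each $z$ the set $\{\rho:|k\cdot\om|<2t\}$ has measure $\lesssim\tau:=t/|Q(k)|$.

If we replace by $0$ all $z_a$ with $r_a\le\tau$, then $k\cdot\om$ changes by at most $t$. There remain at most $J$ variables, with $1\le J\lesssim|\log\tau|^{2/\theta}$. For both laws in D, the density $p_y$ of $y\gamma_a$ satisfies
$$\int\sup_{e^{-h}\le y\le1}p_y\le1+Ch,\qquad 0<h\le1 .$$
Divide the unit range of $\log\eps$, for fixed $L$, into $J$ equal parts. We see that the supremum over $\eps$ of the joint densities of the remaining variables has integral $\le J(1+C/J)^J\lesssim J$. By Fubini's theorem,
$$\int_\cD\sup_\eps\PP_\eps(|k\cdot\om|<t)\,d\rho\lesssim J\tau\lesssim\tau^{0.95}.$$

We sum over the conditions of level $n$. For $k\in\cK_n(0)$ only $a=0$ matters in the first line of \eqref{good}. For other $k$ and $|a|\ge N_n^3$, Lemma \ref{lClass}(i) gives $\tau\lesssim\G_n^{-1}|a|^{-9/4}$, and $0.95\cdot\frac94>2$. In the second line we sum over three points of $\Z^2$, and $0.95\cdot7>6$. All remaining choices number at most $\exp o(K_n^{1-\kappa})$. The total is at most $\sum_n\G_n^{-1/2}$. This is summable in $L$, and the lemma follows.
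\end{proof}

\begin{lemma}\label{lFirst}
One can choose $n_1(L)\to\infty$ so that, for almost every $\rho$ and all large $L$, \eqref{good} holds for all $z\in\cX$, all $n\le n_1$ and all non-transversal $k$.
\end{lemma}

\begin{proof}
Fix $n_1$ first. The vectors concerned have bounded $|k|_1$. Their number, and $\jb k$, are bounded by a power of $L$.

The product of $\sum\pm k_a\lambda_a$ over all choices of signs is a polynomial in $\rho$, of bounded degree and with integer coefficients. It is not zero: for generic $g$ the functions $m\mapsto\lambda_a$ have distinct branch points, and so are linearly independent. Its maximum on $\cD$ is therefore bounded from below. Each factor is bounded by a power of $L$.

By Lemma \ref{lRemez}, the $\rho$ for which $|k\cdot\lambda|<2\G_1^{-1}$ for some such $k$ have measure at most $L^{C}\G_1^{-1/C}$, with $C=C(n_1)$. For large $L$ this is $\le L^{-2}$, and also $|k\cdot\zeta|\le|k|_1e^{-L}\le\G_1^{-1}$. Both inequalities persist if $n_1$ grows slowly enough with $L$. We conclude by the Borel--Cantelli lemma.
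\end{proof}

\section{The twist}\label{sTwist}

We fix $\rho$ as in Lemma \ref{lGen}, and a level $n>n_1$. Put
$$K=K_n,\qquad N=N_n,\qquad\Theta=L+K^{0.97}.$$
Notice that $\Theta=o(K)$ and $\log N=o(\Theta)$. A superscript $\flat$ means that we keep only the non-linear terms with $\s<100\Theta$ and $|a|\le e^{100\Theta}$, with their rational coefficients.

Let $(w,\zeta)\in\cO$ be such that $\om$ is good at all levels $<n$, and let $k\in\cK_n$ be non-transversal. Define
$$W_{ap}=\frac1{2\om_a}\frac{\partial\La^\flat_a}{\partial\om_p},\qquad\tilde k=k(I-W)^{-1},\qquad v_a=\frac{\tilde k_a}{2\om_a}.$$
We shall see that $W$ is small. If $\om$ varies with $\xi$ so that the $\om_a^2-\La_a^\flat$ stay constant, the derivative of $k\cdot\om$ in $\xi_b$ is $\sum v_a\partial_{\xi_b}\La_a^\flat$.

\begin{proposition}\label{pTwist}
There exists $b$, with $|b|\le N^{0.96}$, such that
$$\Big|\sum_av_a\,\partial_{\xi_b}\La^\flat_a\Big|\ge N^{-6}.$$
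\end{proposition}

\subsection{A polynomial bound}
Proposition \ref{pBound} loses a factor $e^{2\de\varpi_b}$ in $\partial_{\xi_b}\La_a$. We first reduce the loss in $b$ to a power.

\begin{lemma}\label{lPoly}
There are constants $C_1,C_2$ with the following property. Let $|a|,|b|\le M$, $M\ge2$, and $K_*=L+\s_\alpha+C_1\log M$. If $\om$ is good at all levels $j$ with $K_j\le C_2K_*$, then
$$|\La_{a,\alpha+\ee_b}|\le e^{3\de K_*}.$$
\end{lemma}

\begin{proof}
Truncate at $3M+K_*^{1/\theta}$. We denote by $P$ various quantities bounded by $M^Ce^{o(K_*)}$, with $C$ independent of $C_1$.

By Lemma \ref{lAnc}(ii), the denominator of $\La_{a,\alpha+\ee_b}$ is a product of forms $k'\cdot\om$, where
$$k'=k(\nn)+s_1\ee_p+s_2\ee_b+s_3\ee_q.$$
Here $\nn$ divides $\xi^\alpha$ and $q$ is the output of an ancestor. So $k'\in\cK'_j$ with $K_j\asymp K_*$. By \eqref{good} and Lemma \ref{lClass} all these forms have modulus $\ge1/P$.

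Now cap the weights at $K_*$. Our term has capped order $<3K_*$, and we let $\bar n$ be minimal with $K_{\bar n}\ge3K_*$. At the levels with $2K_j<K_*$, by \eqref{order}, only the first leg of a term can feel the cap. There we keep the standard $\G_j$, and \eqref{dio} holds with $\varkappa=1$.

At most four levels remain. A monomial of capped weight $\le12K_*$ has at most twelve capped legs. So at these levels \eqref{dio} involves a list of $J\le P$ vectors $k'$. We do not know that $\om$ satisfies these conditions, and we avoid them by the maximum principle.

Choose $r=1/P$ so small that moving $\om$ by $r$ in $\ell^\infty$ changes the factors of the denominator, and the divisors of the lower levels, by less than one half of their modulus. There is a real vector $\beta$ in the unit cube with $|k'\cdot\beta|\ge1/(4J)$ for the whole list. There is also $r'\in[r/2,r]$ at distance $\ge r/(8J)$ from all the numbers $|k'\cdot\om|/|k'\cdot\beta|$. For complex $t$ with $|t|=r'$ we get $|k'\cdot(\om+t\beta)|\ge1/P$.

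Hence $\om+t\beta\in\Omega_{\bar n}(1/2)$, if at the remaining levels we take for $\G_j$ a suitable $P$. The resulting sequence is admissible when $C_1$ is large, since $K_j^{-1}\log P\le C/C_1+o(1)$ at those levels. Proposition \ref{pBound} gives the desired bound on the circle $|t|=r'$. The coefficient is holomorphic in the disc, so the bound holds at $t=0$.
\end{proof}

\subsection{The dominant mode}
Let $d(a)=\min\{[a-p]:p\in\supp k\cup\{0\}\}$ and
$$E=\{a:d(a)\le(\log N)^{2/\theta}\},\qquad R=N^{2\theta},\qquad\jb a_R=\min(\jb a,R).$$
By Lemma \ref{lClass}(ii), $\#E\le R$, and $|a|\le3N^3$ on $E$.

If $\La_{a,\alpha}$ depends on $\om_p$, then $d(p)^\theta\le d(a)^\theta+\s_\alpha$. So Corollary \ref{cLip}(i) and \eqref{mono} give
$$\sum_p|W_{ap}|\vartheta_p\le e^{-L/2}\vartheta_a\qquad\text{for }\vartheta_a=1,\quad \vartheta_a=\jb a^{-1},\quad\vartheta_a=e^{d(a)^\theta/2}.$$
By a Neumann series and Lemma \ref{lClass}(ii),
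\begin{equation}\label{ktilde}
\sum|\tilde k_a-k_a|e^{d(a)^\theta/2}\le2e^{-L/2}K,\qquad\sum|\tilde k_a|\le2K,\qquad\sum\frac{|\tilde k_a|}{\jb a}\ge\frac1{2N}.
\end{equation}
Let $T=C_3\log N$, with $C_3$ large, and for $|b|\le N$ put
$$\sT(b)=\sum_{p\in E}v_p\sum_{\s_\alpha\le T}(1+\alpha_b)\La_{p,\alpha+\ee_b}\xi^\alpha .$$
Then
\begin{equation}\label{tail}
\Big|\sum_pv_p\,\partial_{\xi_b}\La_p^\flat-\sT(b)\Big|\le N^{-10}.
\end{equation}
Indeed, since $\Theta=o(K)$, Lemma \ref{lPoly} applies to all the coefficients involved. It bounds them by $e^{3\de(L+\s_\alpha)}(N+|p|)^C$. For $p\notin E$ we use the first inequality in \eqref{ktilde}. For $p\in E$ and $\s_\alpha>T$ we use \eqref{mono} and $\s_\alpha\ge2L$.

Let $\mathsf p_p=\jb p_R^6$ for $p\ne0$, and $\mathsf p_0=1/100$. For the rest of this section, {\it $a$ is a point where $\mathsf p_p|v_p|$ is maximal on $E$}, with a fixed representative in $\Z^2$. Then
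\begin{equation}\label{dom}
|v_p|\lesssim\frac{\jb a_R^6}{\jb p_R^6}|v_a|\quad(p\in E),\qquad\sum_{p\in E}\jb p^3_R|v_p|\lesssim\jb a_R^6|v_a|\le R^6|v_a| .
\end{equation}
By \eqref{ktilde} and the Cauchy--Schwarz inequality, $\sum_E|v_p|\gtrsim N^{-2}K^{-1}$. Also $|v_a|\lesssim K\jb a^{-2}$ and $K\le R$. Therefore
\begin{equation}\label{va}
|v_a|\gtrsim N^{-2}R^{-7},\qquad|a|\le N^{1.01}.
\end{equation}

\subsection{The effect of a probe}
Let $\cH$ and $S$ be the unions of the sets $\cH(p,\alpha)$ and $S(w_p\xi^\alpha)$ over $p\in E$, $\s_\alpha\le T$. By \eqref{count} each has at most $R^2$ elements. For a term $(\nn;c)$ of order $\s$ we write $\nu=k(\nn)\cdot\om$. Since $\om_p=g(p)+O(\jb p^{-2})$, \eqref{order} gives
\begin{equation}\label{nu}
\nu=\pm g(c)+O\big((1+\s)^{2/\theta}\jb c\big).
\end{equation}
Put
$$\sD_b(c,\nu)=\om_{b+c}^2-(\om_b+\nu)^2 .$$
We say that $b\in\Z^2$ is a {\it probe} if $N^{0.009}\le|b|\le N^{0.96}$, $2b\notin S+S$, and $|\sD_b|\ge|b|^{1.9}$ for all terms of $\cH$ with $c\ne0$.

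\begin{lemma}\label{lEffect}
There is a number
$$\sT_0=\sum_{p\in E}v_p\big(2f'''(0)-2f''(0)^2/m+o(1)\big),$$
independent of $b$, such that for every probe $b$
\begin{multline*}
\sT(b)=\sT_0-f''(0)^2\sum_{p\in E\setminus0}v_p\sum_{\pm,\pm}\frac1{\sD_b(\pm p,\pm\om_p)}\\
+O\Big(\sum_{p\in E}|v_p|\Big(|b|^{-3.8}+\sum_{0<\s_\alpha\le T}e^{-\s_\alpha/2}\max_{\cH(p,\alpha),\,c\ne0}|\sD_b|^{-1}\Big)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
All series are restricted to the terms of $\cH$. None of these has the leg $b$, since $b\notin S$. If $c=0$ and $k(\nn)\ne0$, then $|\nu|=N^{o(1)}$ by \eqref{good} and \eqref{nu}. So for these terms too $|\sD_b|\ge|b|^{1.9}$. Moreover
\begin{equation}\label{cancel}
\frac1{\sD_b(0,\nu)}+\frac1{\sD_b(0,-\nu)}=\frac2{4\om_b^2-\nu^2}=O(|b|^{-4}).
\end{equation}
If $c=0$ and $k(\nn)=0$ we set $1/\sD_b=0$.

\smallskip
{\it First order in $w_b$.} Let $\chi_{c,\nn}=U_{b+c,w_b\nn}$. Because $2b\notin S+S$, the recursion \eqref{rec} does not mix the outputs $b+c$ and $-b+c'$. It gives
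$$\chi_{c,\nn}=\frac1{\sD_b(c,\nu)}\Big(\sum_{\beta\ne0}\La_{b+c,\beta}\,\chi_{c,\nn/\xi^\beta}-\big(f'(U)(1+\chi)\big)_{c,\nn}\Big).$$
By \eqref{product}, $\|\chi\|_\de\lesssim|b|^{-1.9}$. Hence $\chi_{c,\nn}=-f'(U)_{c,\nn}/\sD_b(c,\nu)$, up to a series of norm $O(|b|^{-3.8})$.

Let $\phi$ be the coefficient of $w_b$ in $U$. That of $\bar w_b$ is $\iota\phi$. In the product $\phi\,\iota\phi$ only opposite signs of $b$ contribute to $\cH$, again because $2b\notin S+S$. Therefore $\phi\,\iota\phi=2+\Psi$, with
\begin{equation}\label{Psi}
\Psi_{c,\nn}=-f'(U)_{c,\nn}\sum_{\pm,\pm}\frac1{\sD_b(\pm c,\pm\nu)}+O(e^{\de\s}|b|^{-3.8}).
\end{equation}

\smallskip
{\it First order in $\xi_b$.} Let $\psi$ and $\Xi$ be the coefficients of $\xi_b$ in $U$ and $\La$. By \eqref{Lind} they solve \eqref{hom} with right-hand side $-f''(U)\phi\,\iota\phi$. Outputs of the form $\pm2b+c'$ do not enter the equations indexed by $\cH$. The constant term of $\psi$ is $\psi_0=-2f''(0)/\om_0^2$. So $(\psi-\psi_0,\Xi)$ solves \eqref{hom} on $\cH$ with
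$$G=G^0-f''(U)\Psi,\qquad G^0=-2\big(f''(U)-f''(0)\big)-\psi_0\big(f'(U)-\La_0\big).$$

The series $G^0$ does not depend on $b$, and we let $\sT_0$ be its contribution to $\sT(b)$. For $\alpha=0$ we use $\Xi_{p,0}=-G_{p,w_p}$. This gives the leading part of $\sT_0$ and, by \eqref{Psi} and \eqref{cancel}, the explicit sum in the lemma. For $\alpha\ne0$ we use Corollary \ref{cLip}(ii), \eqref{product}, \eqref{Psi} and \eqref{cancel}. The total loss is $O(e^{5\de\s_\alpha})$, while $\xi^\alpha\le e^{-0.99\s_\alpha}$. This gives the $o(1)$ in $\sT_0$, and the error term.
\end{proof}

\subsection{The choice of probes}
A non-linear term $(\nn;c)\in\cH$ with $c\ne0$ is a {\it satellite} if
$$\min(|c-a|,|a|)\le\s^{3/\theta}.$$

\begin{lemma}\label{lProbe}
(i) There is a probe $b_0$ such that $|\sD_{b_0}|\ge N^{2.8}$ for all terms of $\cH$ with $c\ne0$.

(ii) If $a\ne0$, there is a probe $b$ such that
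$$\sD_*:=|\sD_b(a,-\om_a)|\le\min(|b|^3,N^{2.7}),$$
and such that each term $(\nn;c)\ne(\bar w_a;a)$ of $\cH$ with $c\ne0$ has one of the following properties:
\begin{itemize}
\item $|\sD_b|\ge R^7\sD_*$;
\item it is a satellite and $|\sD_b|\gtrsim e^{-\de\s}\jb{c-a}_R^{-3}\,\sD_*$.
\end{itemize}
\end{lemma}

\begin{proof}
$\sD_b$ is the product of the two factors $\om_{b+c}\mp(\om_b+\nu)$, whose sum is $2\omega_{b+c}$. Up to an error $O(\jb b^{-2}+\jb{b+c}^{-2})$ they equal
$$F_1(b)=2g(b,c)+g(c)-\nu,\qquad F_2(b)=g(b+c)+g(b)+\nu .$$
In all the cases below this error is negligible, so that
\begin{equation}\label{factor}
|\sD_b|\gtrsim\jb{b+c}^2\min(|F_1(b)|,|F_2(b)|).
\end{equation}

Let $\mathcal P$ consist of the polynomials $F_1,F_2$ of the terms with $c\ne0$, and of $g(2b-c')$ for $c'\in S+S$. The latter include $4g(b+c)$. There are $O(R^4)$ of them. Let $\Pi$ be a parallelogram and $\|F\|=\max_\Pi|F|$. By Lemma \ref{lRemez}, outside a fraction $o(1)$ of $\Pi$,
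\begin{equation}\label{remez}
|F|\ge R^{-10}\|F\|\qquad\text{for all }F\in\mathcal P .
\end{equation}
If such a point is moved along each side by at most $N^{-0.01}$ times that side, each $F$ changes by $O(N^{-0.01}\|F\|)=o(|F|)$.

\smallskip
{\it The probe $b_0$.} Take $\Pi=[B,2B]^2$ with $B=N^{0.95}$. Then $\|F_1\|\gtrsim B$, and the other norms are $\gtrsim B^2$. A lattice point next to a point satisfying \eqref{remez} has $|\sD_b|\gtrsim R^{-20}B^3$. This proves (i).

\smallskip
{\it The case $0<|a|\le N^{0.01}$: a line.} We use the coordinate
$$x=2g(b,a)+g(a)+\om_a,$$
which is the polynomial $F_1$ of $(\bar w_a;a)$, and a $g$-unit coordinate $y$ in the direction $g$-orthogonal to $a$. Let $B=N^{1/2}$, $x_0=N^{-0.02}$ and $\Pi=[x_0,2x_0]\times[B,2B]$.

By Dirichlet's theorem and Lemma \ref{lGen}(i), there is $h\in\Z^2$ with $|h|\le N^{0.05}$ and
$$N^{-0.18}\lesssim|g(a,h)|\lesssim N^{-0.04}.$$
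Given a point of $\Pi$, take a nearest lattice point and add to it a suitable multiple $jh$, $|j|\lesssim N^{0.19}$. We obtain a lattice point $b$ which differs from the given point by $O(N^{-0.04})$ in $x$ and by $O(N^{0.24})$ in $y$. This displacement is allowed. We have $\sD_*\asymp B^2x_0$.

The quadratic polynomials have norm $\gtrsim B^2$. If $c$ is not parallel to $a$, then $\|F_1\|\gtrsim B/|a|$. If $c=sa$, then
$$F_1=sx+A,\qquad A=g(c)-\nu-s(g(a)+\om_a),$$
and $\|F_1\|\gtrsim|A|+|s|x_0$. So \eqref{factor} and \eqref{remez} give $|\sD_b|\ge R^7\sD_*$, unless $c=sa$ and $|A|<N^{-0.01}$.

Consider such an exceptional term, different from $(\bar w_a;a)$. By Lemma \ref{lGen}(iii) it is not linear. By \eqref{nu}, up to $O(\s^{2/\theta}|c|)$, $A$ equals $2s(s-1)g(a)$ or $-2sg(a)$. Dividing by $|c|=|s||a|$ we see that the term is a satellite. In particular $|s|^{-1}\le1+\s^{3/\theta}$. For these terms we require in addition that
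$$|F_1|\ge e^{-\de\s}\jb{c-a}_R^{-3}x_0 .$$
This excludes a fraction of $\Pi$ which is at most $\sum2|s|^{-1}e^{-\de\s}\jb{c-a}_R^{-3}=o(1)$. Since $|b+c|\gtrsim B$ when $c$ is parallel to $a$, we get the second property in (ii). Finally \eqref{remez} gives $|F_1|\ge N^{-0.04}$ for these terms, so $b$ is a probe.

\smallskip
{\it The case $\varrho:=|a|>N^{0.01}$: an ellipse.} Up to $o(1)$, the polynomial $F_2$ of $(\bar w_a;a)$ is $F(b)=2g(b,b+a)$. The ellipse $\{F=0\}$ passes through $0$ and has curvature $\asymp\varrho^{-1}$. Along its arc $|b|\le\varrho^{0.95}$ the tangent turns by an angle $\asymp\varrho^{-0.05}$.

Let $H=\lceil\varrho^{0.06}\rceil$. Use the vectors $h=(H,j)$, or the vectors $h=(j,H)$, with $|j|\le2H$. We find $\gtrsim\varrho^{0.01}$ points of the arc, at mutual distances $\gtrsim\varrho^{0.94}$, where the tangent is parallel to such an $h$.

Three of these points span a triangle whose heights are $\gtrsim\varrho^{0.88}$. So at most two of them lie within $\varrho^{0.8}$ of a given line. Since $\varrho^{0.01}\gg R^4$, one of them, $b_*$, lies
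\begin{itemize}
\item at distance $\ge\varrho^{0.93}$ from $\frac12(S+S)$, a set which contains $S=-S$ and $0$;
\item at distance $\ge\varrho^{0.8}$ from all the lines $\{F_1=0\}$, $c\ne0$, and $\{F_2-F=0\}$, $c\ne0,a$.
\end{itemize}

We now find lattice points very close to the ellipse, by the argument of \cite{BaC}. Let $b'$ be a lattice point inside the ellipse, at bounded distance from $b_*$. Then $-C\varrho\le F(b')\le0$ and
$$F(b'+jh)=F(b')+4jg(b'-b_*,h)+2j^2g(h).$$
So for any $x\in[\varrho^{0.6},2\varrho^{0.6}]$ there is a lattice point $b=b'+jh$ with
$$|b-b_*|\lesssim\varrho^{1/2},\qquad|F(b)-x|\lesssim\varrho^{0.56}.$$
We have $\sD_*\asymp\varrho^{2.6}$. For $c\ne0,a$, \eqref{factor} gives $|\sD_b|\gtrsim\varrho^{2.66}\gg R^7\sD_*$.

For $c=a$ we have $|F_1|\gtrsim\varrho^{0.8}$ and $F_2=x+\nu+\om_a+O(\varrho^{0.56})$. The term $(w_a;a)$ thus has $|\sD_b|\gtrsim\varrho^{2.8}$. The non-linear terms with $c=a$ are satellites. We choose $x$ so that for all of them
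$$|x+\nu+\om_a|\ge e^{-\de\s}\varrho^{0.6}+\varrho^{0.57}.$$
This excludes a set of measure $o(\varrho^{0.6})$. With \eqref{factor} and \eqref{va} we get (ii).
\end{proof}

\subsection{Proof of Proposition \ref{pTwist}}
By Lemma \ref{lEffect} and \eqref{dom},
$$\sT(b_0)=\sT_0+O(R^6N^{-2.8}|v_a|).$$
If $a=0$, then $\sum_{E\setminus0}|v_p|\le|v_0|/10$. By Lemma \ref{lGen}(ii), $|\sT(b_0)|\gtrsim|v_0|$, and we conclude by \eqref{va} and \eqref{tail}.

Let $a\ne0$, and take $b$ from Lemma \ref{lProbe}(ii). In Lemma \ref{lEffect}, the error $|b|^{-3.8}$ and the terms with $|\sD_b|\ge R^7\sD_*$ contribute $O(R^{-1}|v_a|/\sD_*)$, by \eqref{dom}. It remains to bound, for $\alpha\ne0$, the contribution of $(\bar w_a;a)$ and of the satellites. Let $P=\s_\alpha^{3/\theta}$, and let $(\nn;c)\in\cH(p,\alpha)$ be one of these terms.
\begin{itemize}
\item If $|a|\le2P$, then $\jb{c-a}_R\lesssim P\jb p_R$, and we use the second inequality in \eqref{dom}.
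\item If $|a|>2P$, then $|c-a|\le P$ and $|c|>P$. Hence $[p-a]\le2P$, and we use the first inequality in \eqref{dom}.
\end{itemize}
In both cases the sum over $p$ is $\lesssim P^{11}e^{\de\s_\alpha}|v_a|/\sD_*$. Since $\sum_{\alpha\ne0}P^{11}e^{(\de-1/2)\s_\alpha}=o(1)$, we obtain
$$|\sT(b)-\sT(b_0)|=\big(f''(0)^2+o(1)\big)\frac{|v_a|}{\sD_*}\ge N^{-5}.$$
By \eqref{tail}, one of $b$ and $b_0$ has the required property.\qed

\section{Proof of the theorem}\label{sProof}

We fix $\rho$ for which Lemmas \ref{lTrans}, \ref{lFirst} and \ref{lGen} hold. Let
$$\cX'=\{z\in\cX:\ |w_b|\ge e^{-2\varpi_b}\text{ for all }b\}.$$
Fix all coordinates of $z$ except $z_b$. By \eqref{lip}, the set where $|w_b|<e^{-2\varpi_b}$ has diameter $\le4e^{-2\varpi_b}$. The density of $z_b$ is $\lesssim e^{2\varpi_b}$. Since $\sum e^{-2\varpi_b}=o(1)$, we get $\PP_\eps(\cX')\to1$.

\subsection{Divisors controlled by the data}

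\begin{lemma}\label{lBall}
Let $n>n_1$, and let $k\in\cK_n$ be non-transversal. The set $\Sigma$ of those $z\in\cX'$ for which $\om$ is good at all levels $<n$, and $|k\cdot\om|<t$, has probability $\le te^{C\Theta}$. The constant $C$ does not depend on $n_1$.
\end{lemma}

\begin{proof}
Let $z\in\Sigma$, with corresponding point $X$. The estimates in Lemma \ref{lFix} show that $d\cF^\flat(X)$ has norm $o(1)$ in $|\cdot|_0$ and in $|\cdot|_{1/2}$. Define a real linear form by
$$l_z(\dot z)=k\cdot\dot\zeta,\qquad(\dot w,\dot\zeta)=(I-d\cF^\flat(X))^{-1}(\dot z,0).$$
Its norm on $\ell^\infty$ is at most $N^2$, by Lemma \ref{lClass}(ii).

Take $b$ from Proposition \ref{pTwist}. Then $\varpi_b\le\Theta$. Let $\dot w=(w_b/|w_b|)\ee_b$, and determine first $\dot\zeta$ and then $\dot z$ from the equation above. We get
$$|l_z(\dot z)|=2|w_b|\Big|\sum v_p\partial_{\xi_b}\La_p^\flat\Big|\ge e^{-3\Theta},\qquad|\dot z_p|\le2\min\big(1,e^{(\Theta-\varpi_p)/2}\big).$$
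The modes with $\varpi_p\ge10\Theta$ contribute at most $2N^2e^{-4.5\Theta}$, and there are $O(\Theta^{2/\theta})$ other modes. Hence
$$|l_z(\mathfrak z)|\ge e^{-4\Theta}\quad\text{for some }\mathfrak z\in\{\ee_p,\ii\ee_p:\ \varpi_p<10\Theta\}.$$
Let $\Sigma_{\mathfrak z}$ be the part of $\Sigma$ where this holds for a given $\mathfrak z$.

By Lemma \ref{lFix}, the terms omitted from $\cF^\flat$ have total Lipschitz constant $\le e^{-10\Theta}$. By Cauchy's estimate on the polydiscs \eqref{radius}, the second derivative of $\cF^\flat$ is $\le e^{C\Theta}$ on a $|\cdot|_0$-ball of radius $e^{-C\Theta}$ around $X$. At points coming from $\Sigma$, the rational coefficients of $\cF^\flat$ agree with the extended ones. So, if $z'\in\Sigma$ and $h=\|z'-z\|_{\ell^\infty}\le\frac12e^{-C\Theta}$,
$$|k\cdot(\om'-\om)-l_z(z'-z)|\lesssim N^2(e^{-10\Theta}+e^{C\Theta}h)\,h .$$

Let $C'=C+5$. It follows that two points of $\Sigma_{\mathfrak z}$ on a line of direction $\mathfrak z$, if closer than $e^{-C'\Theta}$, are closer than $4te^{4\Theta}$. So $\Sigma_{\mathfrak z}$ meets each such line in a set of length $\lesssim te^{(4+C')\Theta}$. The density of $z_p$ is $\lesssim e^{20\Theta}$. Fubini's theorem and a sum over $\mathfrak z$ finish the proof.
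\end{proof}

By Lemma \ref{lBall}, Lemma \ref{lClass}(ii) and \eqref{Gamma}, the probability that $z\in\cX'$, and that \eqref{good} first fails at a level $n>n_1$ for a non-transversal $k$, is at most
$$\sum_{n>n_1}\exp\Big(o(K_n^{1-\kappa})+C(L+K_n^{0.97})-K_n^{1-\kappa}-n_1L\Big).$$
This tends to $0$, because $n_1\to\infty$ and $1-\kappa>0.97$. Together with Lemmas \ref{lTrans} and \ref{lFirst} this shows that, with probability tending to $1$, $z^0\in\cX'$ and $\om(\rho,z^0)$ is good at every level.

\subsection{The invariant torus}
Let $z^0$ be such a point, with corresponding $(w,\om)$. Then all extended coefficients equal the true ones. By Proposition \ref{pBound}, \eqref{product} and \eqref{mono}, the series $U$, $DU$, $D^2U$, $\La$ and $f(U)$ converge absolutely and uniformly on the torus $w(\varphi)=(e^{\ii\varphi_a}w_a)$. So \eqref{Lind} holds there, and $\mu_a=\lambda_a^2$ by \eqref{fix}.

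Along $\varphi+t\om$ the time derivative is $\ii D$. Hence
$$u(t,x)=\sum_{a\in\Z^2}U_a\big(w(\varphi+t\om)\big)e^{\ii a\cdot x}$$
is a real and even solution of \eqref{beam}. Its coordinates are $\Phi(\varphi+t\om)$, where $\Phi(\varphi)=Z(w(\varphi),\zeta)$, and $\Phi(0)=z^0$.

The map $\Phi$ is continuous into $\mathcal G$, since its components are continuous and $|\Phi_a|\le2r_a$. It is injective, since $Z-w$ has Lipschitz constant $o(1)$ and no $w_a$ vanishes. This proves (i). Every non-zero integer vector lies in some $\cK_n(0)$, and $|\zeta_a|\le e^{-L}\jb a^{-2}$, which gives (ii). Finally (iii) follows from \eqref{close}, applied at $\varphi$ and at $0$.\qed

\section{An example}

For the equation
$$u_{tt}+\Delta_g^2u+mu+u^2=0$$
no mass has to be excluded. If $u$ solves it, then $s^2u(st,x)$ solves the equation with parameters $(sg,s^2m)$, and in D this only replaces $\eps$ by $s^2\eps$. Allow constant factors in the bounds (ii) and (iii). The set of parameters for which the conclusion holds then has full measure and is invariant under this scaling. So for {\it every} $m>0$ and almost every $g$, the solution with datum D is global and almost periodic with probability tending to one.

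\appendix
\section{}

\subsubsection{Transversality}
We use the Remez inequality of Brudnyi and Ganzburg \cite{BG}.

\begin{lemma}\label{lRemez}
Let $F\ne0$ be a real polynomial of degree $\le r$, and let $\Pi\subset\R^d$ be a convex body. The set $\{|F|\le t\max_\Pi|F|\}$ occupies a fraction $\le4d\,t^{1/r}$ of $\Pi$.
\end{lemma}

\subsubsection{Generic parameters}

\begin{lemma}\label{lGen}
For almost every $\rho$ the following hold, with constants depending on $\rho$.
\begin{itemize}
\item[(i)] $|g(x,y)|\gtrsim(|x||y|)^{-3}$ for all non-zero $x,y\in\Z^2$.
\item[(ii)] $mf'''(0)\ne f''(0)^2$.
\item[(iii)] If $a$ and $c=sa$ are non-zero points of $\Z^2$, then
$$|g(c)\pm\lambda_c-s(g(a)+\lambda_a)|\gtrsim|c|,$$
except when $c=a$ and the sign is $+$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) follows from the Borel--Cantelli lemma, since $g\mapsto g(x,y)$ is a linear form of norm $\gtrsim|x||y|$. Condition (ii) excludes at most one mass.

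For (iii) put $h_\pm(c)=(g(c)\pm\lambda_c)/\sqrt{g(c)}$. We must bound $|h_\pm(c)-\operatorname{sgn}(s)h_+(a)|$ from below. For $c=\pm a$ this follows from $h_+(a)-|h_-(a)|=2\sqrt{g(a)}$. For $c\ne\pm a$ we have $|\sqrt{g(c)}-\sqrt{g(a)}|\gtrsim1$, because $a$ and $c$ are parallel. Also
$$h_+(c)=2\sqrt{g(c)}+O(|c|^{-3}),\qquad h_-(c)=O(|c|^{-3}).$$
So the bound holds for all but finitely many pairs. For a fixed pair, $|h_\pm(c)|-h_+(a)$ is analytic in $m>0$. As $m\to\infty$ it is equivalent to $\sqrt m\,(g(c)^{-1/2}-g(a)^{-1/2})$. Hence it vanishes for at most countably many $m$.
\end{proof}

\end{document}
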